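\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\sh}{^{\sharp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\begin{center}
{\LARGE A rearrangement inequality for twisted convolution\\[.2cm]
and fractional integration}\\[.4cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
{\bf Key words.} Twisted convolution, rearrangement, fractional integration,
Laguerre multipliers, magnetic ground states

\bigskip
{\bf AMS(MOS) subject classifications.} 42C10, 26D15, 33C45, 35Q55

\section{Introduction}

We prove an analogue of the Riesz rearrangement inequality for twisted
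convolution. The usual symmetric decreasing rearrangement fails in this
setting. We repair it by passing to a level function, in the sense of Halperin
\cite{Ha}, relative to the first Laguerre function. It follows that, for
$p\le2\le q$, the fractional integrals which Gasper, Stempak and Trebels
\cite{GST} introduced for Laguerre expansions have exactly the same $(p,q)$
norms as their counterparts on all of $\C^n$, and that the extremal functions
are twisted translates of radial ones. It also follows that, in two and three
dimensions, ground states of the nonlinear Schr\"odinger equation in a constant
magnetic field are rotationally symmetric, wh…39876 tokens truncated…mmetric about some $y_0$ and nonincreasing in $|y-y_0|$.
\end{theorem}

For $\sigma=1$ the minimizers are, after normalization, the ground states of
${\cal H}u+\mu u=|u|^{q-2}u$. Their existence, and the question of their
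symmetry, go back to Esteban and Lions \cite{EL}. Bonheure, Nys and Van
Schaftingen \cite{BNV} proved symmetry and uniqueness for weak fields, which in
our scaling means large $\mu$. Dolbeault, Esteban, Laptev and Loss \cite{DELL}
gave numerical evidence for symmetry in the plane. To our knowledge the case
of arbitrary field strength has been open.

If $\sigma=1$ and $d=0$, a multiple of $v$ solves
$-\Delta v+(|z|^2/4+\mu)v=v^{q-1}$. For $\mu>-n$ and subcritical $q$ this
equation has only one positive radial solution of finite energy
\cite{HO1,HO2}. So in that case the ground state is unique up to a phase
factor and a twisted translation.

\medskip\noindent
Section 2 contains the proof of Theorem 1.1. Its framework is Talenti's
comparison of level sets \cite{Ta}, iterated along resolvents as in V\'azquez
\cite{Va}. Estimating the magnetic term through the flux across a level set is
an idea of Erd\H{o}s \cite{Er}; see also \cite{LT}. The new ingredients are
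the level function and a test function built from it, which together give the
error terms a sign. Theorem 1.2 is proved in Section 3 and Theorem 1.4 in
Section 4.

\section{Proof of the rearrangement inequality}

Let $f\in L^1+L^2$ and write $f\sh=\gamma F$. We call
$${\cal C}_f=\{\xi\in(0,1):\ \widehat M_f(\xi)=M_f(\xi)\}$$
the contact set, and we call the components of its complement in $(0,1)$ gaps.
The least concave majorant is affine on each gap and has the same limits at $0$
and $1$ as $M_f$. Hence $F=f^*/\gamma$ a.e. on ${\cal C}_f$, and on each gap
$F$ is a positive constant, namely the quadratic mean of $f^*/\gamma$ over the
gap. Put $\theta_f=1$ on ${\cal C}_f$ and $\theta_f=f^*/f\sh$ on the gaps. Then
$\theta_f^2$ has mean one over each gap, and $M_f\le\widehat M_f$ gives
\begin{equation}\label{theta}
f^*=\theta_f\,f\sh,\qquad \int_0^\xi\theta_f^2\le\xi,\quad 0\le\xi\le1 .
\end{equation}
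Integrals over subintervals of $(0,1)$ are taken with respect to $d\xi$.

We often use Hardy's lemma: if $\int_0^\xi h_1\le\int_0^\xi h_2$ for all $\xi$,
then $\int_0^1\Psi h_1\le\int_0^1\Psi h_2$ for every nonincreasing $\Psi\ge0$.
By (\ref{theta}) and the Cauchy--Schwarz inequality it gives, for such $\Psi$,
\begin{equation}\label{hardy}
\int_0^1\Psi\,\theta_f\theta_g\le\int_0^1\Psi .
\end{equation}

\begin{lemma}
Let $f,g\in L^1+L^2$.

{\rm (a)} If $|f|\le|g|$, then $f\sh\le g\sh$.

{\rm (b)} $\int|fg|\,dz\le\int f\sh g\sh dz$ and $\|f\sh\|_2=\|f\|_2$. For
$f,g\in L^2$ we have $\|f\sh-g\sh\|_2\le\|f-g\|_2$.

{\rm (c)} Let $1\le p\le2$ and let $w>0$ be radial and nondecreasing. Then
$\int(f\sh)^pw\,dz\le\int|f|^pw\,dz$. If $p<2$ and the two sides are equal and
finite, then $f\sh=f^*$.

{\rm (d)} If $f\in L^2$ and $q\ge2$, then $\|f\sh\|_q\ge\|f\|_q$.
\end{lemma}

\noindent{\bf Proof.}
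(a) For $c>0$ the set $\{F^2>c\}$ is an interval from $0$ to the smallest point
of $[0,1]$ at which $M_f(\xi)-c\xi$ is maximal. Adding the nondecreasing
function $M_g-M_f$ cannot move this point to the left.

\smallskip\noindent
(b) Combine $\int|fg|\le\int f^*g^*$ with (\ref{hardy}) for
$\Psi=f\sh g\sh/\gamma^2$. The $L^2$ norms agree because
$\widehat M_f(0+)=M_f(0+)$. The last claim follows on expanding the squares.

\smallskip\noindent
(c) The inequality $M_f\le\widehat M_f$ says that
\begin{equation}\label{tail}
\int_{|z|>R}(f\sh)^2dz\le\int_{|z|>R}(f^*)^2dz,\qquad R>0 .
\end{equation}
In particular $f\sh=0$ where $f^*=0$. Since $(f^*)^{p-2}w$ is nondecreasing,
H\"older's inequality and (\ref{tail}) give
$$\int(f\sh)^pw\le\Big(\int(f\sh)^2(f^*)^{p-2}w\Big)^{p/2}
\Big(\int(f^*)^pw\Big)^{1-p/2}\le\int(f^*)^pw\le\int|f|^pw .$$
If $p<2$ and equality holds throughout, then $f\sh$ is a constant multiple of
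$f^*$, and the constant is one.

\smallskip\noindent
(d) By (b) and (\ref{tail}), $(f\sh)^2$ majorizes $(f^*)^2$ in the sense of
Hardy, Littlewood and P\'olya. Since $t\mapsto t^{q/2}$ is convex, (d) follows.

\bigskip\noindent
Let ${\cal D}$ be the class of smooth functions in $L^2$ which tend to zero at
infinity. Let $\omega=d\xi/d|z|$, regarded as a function of $\xi$. Thus
$\omega=\gamma^2\Sigma$, where $\Sigma$ is the area of the sphere of radius
$|z|$. The main step is the following differential inequality.

\begin{lemma}
Let $\ep>0$ and $u\in{\cal D}$, and suppose that $f=u+\ep(H-n)u\in L^2$. Write
$u\sh=\gamma U$ and $f\sh=\gamma F$. Then $U$ is locally absolutely continuous
on $(0,1)$, and
\begin{equation}\label{key}
\int_0^\xi U-\ep\,\omega(\xi)^2\,U'(\xi)\le\int_0^\xi F
\qquad\text{for a.e. }\xi\in(0,1).
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Assume $u\ne0$. Put $\rho=|u|$, $\Lambda=\max\rho$, $\phi=u^*/\gamma$,
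$\theta=\theta_u$ and ${\cal C}={\cal C}_u$. Let $(0,\xi_1)$ be the interval on
which $u^*>0$.

For $\lambda>0$ the function $(\rho-\lambda)_+$ is Lipschitz with compact
support, so its rearrangement $(u^*-\lambda)_+$ is Lipschitz as well
\cite[Chap. 2]{Ba}. Therefore $\phi$ is continuous on $(0,1)$ and locally
Lipschitz on $(0,\xi_1)$. As $M_u$ is of class $C^1$, we have $U=\phi$ at every
point of ${\cal C}$. On a gap $U$ is constant, and it agrees with $\phi$ at
those endpoints which lie in $(0,1)$. So $U$, too, is continuous on $(0,1)$ and
locally Lipschitz on $(0,\xi_1)$. It is positive on $(0,\xi_1)$ and zero
beyond, and being monotone it is locally absolutely continuous on $(0,1)$.
Moreover $\phi'=U'\le0$ a.e. on ${\cal C}$. We also note that $M_u$ cannot be
strictly convex in a neighbourhood of a point of ${\cal C}$.

\medskip\noindent
{\it The test function.}
If $u^*$ is a positive constant on an open interval, then $\phi$ increases
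strictly there. The interval therefore lies in a gap, and $U$ is constant on
it. Hence
\begin{equation}\label{G}
G(u^*(\xi))=\frac{u^*(\xi)}{U(\xi)}=\gamma(\xi)\theta(\xi),\qquad 0<\xi<\xi_1,
\end{equation}
defines a function $G$ on $(0,\Lambda)$. The right side of (\ref{G}) is locally
Lipschitz in $\xi$. It equals $\gamma$ on ${\cal C}$ and a constant multiple of
$u^*$ on each gap, so its derivative is nonpositive a.e. Thus $G(t)$ is
nondecreasing, while $G(t)/t$ is nonincreasing. Consequently $G$ extends to a
locally Lipschitz function on $(0,\Lambda]$.

For $0<t<\Lambda$ let $\Omega_t=\{\rho>t\}$ and $s(t)=|\Omega_t|$. Let $R(t)$
and $\Sigma(t)$ be the radius and the surface area of the centered ball of
volume $s(t)$, and let $\xi_t$ be the value of $\xi$ on its boundary. Then
$u^*(\xi_t)=t$ and $ns=R\Sigma/2$.

By Sard's theorem the regular values of $\rho$ form an open set of full measure
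in $(0,\Lambda)$. On this set $s$ is smooth, with
$-s'(t)=\int_{\rho=t}|\nabla\rho|^{-1}>0$. The Cauchy--Schwarz and
isoperimetric inequalities give
$$X(t):=\int_{\rho=t}|\nabla\rho|\ \ge\ X^*(t):=\frac{\Sigma^2}{-s'}
=\frac{\Sigma}{-R'} .$$
Since $1/R'$ is the radial derivative of $u^*$, and that of $\gamma$ is
$-R\gamma/2$, we have
\begin{equation}\label{Xstar}
X^*-nts=-\Sigma\,\Big(\frac1{R'}+\frac{Rt}2\Big)
=-\Big(\frac{\omega^2\phi'}{\gamma}\Big)(\xi_t).
\end{equation}

Fix a regular value $\lambda$. Let $g=G(\rho)u/\rho$ on $\Omega_\lambda$ and
$g=0$ elsewhere. As $G$ is nondecreasing, $g^*$ equals $\gamma\theta$ on
$(0,\xi_\lambda)$ and vanishes beyond. Therefore, by (\ref{hardy}),
\begin{equation}\label{test}
\int_0^{\xi_\lambda}U\theta^2+\ep Z(\lambda)=\re\ip fg
\le\int_0^{\xi_\lambda}F\,\theta_f\,\theta\le\int_0^{\xi_\lambda}F,
\end{equation}
where $Z(\lambda)=\re\ip{(H-n)u}g$.

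\medskip\noindent
{\it The lower bound for $Z$.}
On $\{u\ne0\}$ put ${\bf v}={\bf A}-\operatorname{Im}(\nabla u/u)$. Then
$$\re(\bar u\,Hu)=-\rho\Delta\rho+|{\bf v}|^2\rho^2 .$$
Locally ${\bf A}-{\bf v}$ is a gradient, so
$-\operatorname{div}(J{\bf v})=B\ge n$. For regular $t$ the divergence theorem
gives $\int_{\rho=t}|{\bf v}|\ge ns$, and hence
$$\int_{\rho=t}\frac{|{\bf v}|^2}{|\nabla\rho|}\ge\frac{(ns)^2}{X}.$$
Green's formula and the coarea formula now yield
\begin{align}
Z(\lambda)&=G(\lambda)X(\lambda)+\int_{\Omega_\lambda}
\Big(G'(\rho)|\nabla\rho|^2+\rho\,G(\rho)\,(|{\bf v}|^2-n)\Big)dz\nonumber\\
&\ge G(\lambda)\big(X(\lambda)-n\lambda s(\lambda)\big)
+\int_\lambda^\Lambda\Big(G'X+tG\,\frac{(ns)^2}X-ns\,(tG)'\Big)dt\nonumber\\
&=G(\lambda)\big(X(\lambda)-n\lambda s(\lambda)\big)
+\int_\lambda^\Lambda(X-nts)\Big(G'-\frac{nsG}X\Big)dt .\label{Z}
\end{align}

The last integrand is nonnegative a.e. Indeed, if $t$ is regular and $\xi_t$
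lies in a gap, then $G'=G/t$, and the integrand equals $G\,(X-nts)^2/(tX)$. For
almost every regular $t$ with $\xi_t\in{\cal C}$ we have $\phi'(\xi_t)\le0$, so
that $X\ge X^*\ge nts$ by (\ref{Xstar}). On this set of levels $G(t)$ is the
value of $\gamma$ at radius $R(t)$. Hence almost everywhere on it
$$G'=-\tfrac12RR'\,G=\frac{nsG}{X^*}\ge\frac{nsG}X ,$$
and both factors are nonnegative.

Dropping the integral in (\ref{Z}) and using $X\ge X^*$, we obtain from
(\ref{G}), (\ref{Xstar}) and (\ref{test}) that
\begin{equation}\label{reg}
\int_0^\xi U\theta^2-\ep\,\theta(\xi)\,\omega(\xi)^2\phi'(\xi)\le\int_0^\xi F
\end{equation}
whenever $u^*(\xi)$ is a regular value in $(0,\Lambda)$. Here we used that
$u^*$ takes a regular value only once, since the level set has measure zero.

\medskip\noindent
{\it Conclusion.}
The locally Lipschitz function $u^*$ maps the remaining points of $(0,\xi_1)$
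into a null set. At almost all of them its derivative therefore vanishes, so
that $\phi'>0$. Hence (\ref{reg}) holds at almost every $\xi\in(0,\xi_1)$ with
$\phi'(\xi)\le0$. If $\xi\in{\cal C}$, then $\theta(\xi)=1$ and
$\int_0^\xi U\theta^2=\int_0^\xi U$. This proves (\ref{key}) a.e. on
${\cal C}\cap(0,\xi_1)$.

On the gaps and beyond $\xi_1$ we have $U'=0$. So it remains to show that
\begin{equation}\label{weak}
\int_0^\xi U\le\int_0^\xi F,\qquad 0\le\xi\le1 .
\end{equation}
Let $\xi_0\in{\cal C}\cap(0,\xi_1)$. As $M_u$ is not strictly convex near
$\xi_0$, the set $\{\phi'\le0\}$ meets every neighbourhood of $\xi_0$ in
positive measure. Passing to the limit in (\ref{reg}) gives (\ref{weak}) at
$\xi_0$.

Next, (\ref{Z}) shows that $Z(\lambda)\ge-n\lambda G(\lambda)s(\lambda)$. The
right side tends to zero with $\lambda$, because
$\int\rho\,G(\rho)\,dz=\int_0^1U\theta^2=\int_0^1U<\infty$. Letting
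$\lambda\to0$ in (\ref{test}) gives (\ref{weak}) at $\xi_1$, and hence on
$[\xi_1,1]$.

Thus (\ref{weak}) holds at both ends of every gap. On a gap its left side is
affine and its right side is concave, so it holds there too. Lemma 2.2 is
proved.

\bigskip\noindent
For real radial $w_1,w_2\in L^2$ we write $w_1\preceq w_2$ if
$\int_0^\xi w_1/\gamma\le\int_0^\xi w_2/\gamma$ for all $\xi\in[0,1]$. For
$0<\ep<1/n$ put
$$Q_H=(1+\ep(H-n))^{-1},\qquad Q_L=(1+\ep(L-n))^{-1}.$$

\begin{lemma}
If $f\in{\cal D}$ and $f\sh\preceq w$, then $Q_Hf\in{\cal D}$ and
$(Q_Hf)\sh\preceq Q_Lw$.
\end{lemma}

\noindent{\bf Proof.}
The function $u=Q_Hf$ is smooth by elliptic regularity. It tends to zero at
infinity by the diamagnetic inequality
$|u|\le(1-\ep n-\ep\Delta)^{-1}|f|$, see \cite{AHS}.

Write $u\sh=\gamma U$, $w=\gamma W$ and $Q_Lw=\gamma V$. On radial functions we
have $(L-n)(\gamma V)=-\gamma\,(\omega^2V')'$, so
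$$\int_0^\xi V-\ep\,\omega^2V'=\int_0^\xi W,\qquad \int_0^1V=\int_0^1W .$$
These identities follow by integration when $W$, and hence $V$, is a polynomial
in $|z|^2$. The general case follows by approximation in $L^2$.

Let $D(\xi)=\int_0^\xi(U-V)$. Then $D(0)=0$, and $D(1)\le0$ by (\ref{weak}).
By (\ref{key}) we have $\ep\omega^2D''\ge D$ a.e. On a component of $\{D>0\}$
the function $D$ would thus be convex and vanish at both ends, which is
impossible. Hence $D\le0$, as claimed.

\bigskip\noindent
{\bf Proof of Theorem 1.1.}
Let $f\in{\cal D}$ and $g\in L^2$. By induction Lemma 2.3 gives
$(Q_H^Nf)\sh\preceq Q_L^Nf\sh$. Since $g\sh/\gamma$ is nonincreasing,
Lemma 2.1(b) and Hardy's lemma give
$$|\ip{Q_H^Nf}g|\le\ip{(Q_H^Nf)\sh}{g\sh}\le\ip{Q_L^Nf\sh}{g\sh}.$$
Take $\ep=t/N$ and let $N\to\infty$. By the spectral theorem this proves the
first inequality of the theorem for $f\in{\cal D}$. It extends to $f\in L^2$ by
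Lemma 2.1(b). Taking $H=L$, and letting $t\to\infty$ to include $r=0$, we get
\begin{equation}\label{Sr}
|\ip{S_rf}g|\le\ip{S_rf\sh}{g\sh},\qquad 0\le r<1 .
\end{equation}
Integration against $d\nu(r)$ completes the proof.

\bigskip\noindent
{\bf Proof of Corollary 1.3.}
Theorem 1.1 and $\|f\sh\|_2=\|f\|_2$ show that $H\ge n$ and that
$$\ip{(1-e^{-t(L+\mu)})f\sh}{f\sh}\le\ip{(1-e^{-t(H+\mu)})f}f,\qquad t>0 .$$
For $\sigma=1$ divide by $t$ and let $t\to0$. For $\sigma<1$ integrate against
$t^{-1-\sigma}dt$. Finally, if $f$ vanishes off $\Omega$, then by (\ref{tail})
$f\sh$ vanishes off the centered ball of the same volume. This gives the
statement on $\Omega$.

\section{Power weights and extremal functions}

We first extend (\ref{Sr}). The kernel $K_r$ depends continuously on
$r\in[0,1)$ as an element of $L^1\cap L^\infty$. So $\ip{S_rf}g$ is a bounded
form on $L^1+L^2$, and it is continuous in $r$. On radial functions $S_r$ has a
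strictly positive kernel. Indeed, there it is a positive multiple of a heat
operator of $-\Delta+|z|^2/4$ if $r>0$, and it is the projection onto $\gamma$
if $r=0$. Apply (\ref{Sr}) to bounded, compactly supported truncations of $f$
and $g$ and use Lemma 2.1(a). It follows that (\ref{Sr}) holds whenever
$f,g,f\sh,g\sh\in L^1+L^2$.

It turns out that the cases of equality are needed only for $r=0$.

\begin{lemma}
Let $f,g,f\sh,g\sh$ be nonzero functions in $L^1+L^2$. Suppose that
$f\sh=f^*$ and
$$\re\ip{P_0f}g=\ip{P_0f\sh}{g\sh}.$$
Then $f=c\,\tau_\zeta f\sh$ and $g=c\,\tau_\zeta g\sh$, where $|c|=1$ and
$\zeta\in\C^n$ are determined by $f$.
\end{lemma}

\noindent{\bf Proof.}
We begin with an observation. Suppose that $\Psi\ge0$ is nonincreasing and
integrable, and that $\int_0^1\Psi\theta_h\ge\int_0^1\Psi$ for some $h$.
Expanding the square and using (\ref{hardy}), we get
$\int_0^1\Psi\,(1-\theta_h)^2\le0$. Thus
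\begin{equation}\label{obs}
\theta_h=1\quad\text{a.e. on }\{\Psi>0\}.
\end{equation}

Every unit vector $e$ in the range of $P_0$ satisfies $e\sh=\gamma$, because
(\ref{Sr}) gives $1\le\ip{e\sh}\gamma^2$. Hence Lemma 2.1(b) gives
$\|P_0f\|_2\le\ip{f\sh}\gamma$, and likewise for $g$. The hypothesis reads
$\re\ip{P_0f}{P_0g}=\ip{f\sh}\gamma\ip{g\sh}\gamma$. So $P_0f\neq0$, and
$e=P_0f/\|P_0f\|_2$ satisfies
$$\ip fe=\ip{f\sh}\gamma,\qquad \ip ge=\ip{g\sh}\gamma .$$

Write $f^*=f\sh=\gamma F$. The first identity gives
$\int_0^1F\le\int f^*e^*dz=\int_0^1F\theta_e$. By (\ref{obs}), $e^*=\gamma$
near the origin. Since $e$ is continuous and vanishes at infinity, there is a
point $\zeta$ with $|e(\zeta)|=\gamma(0)$. But $e=P_0e$ means that
$e(\zeta)=\gamma(0)\ip e{\tau_\zeta\gamma}$. So equality holds in the
Cauchy--Schwarz inequality, and $e=c\,\tau_\zeta\gamma$ with $|c|=1$.

Now put $h=\bar c\,\tau_\zeta^{-1}g$. Then $h\sh=g\sh$, and
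$$\ip{h\sh}\gamma=\ip h\gamma\le\ip{|h|}\gamma\le\ip{h^*}\gamma .$$
By (\ref{obs}) with $\Psi=h\sh/\gamma$ we get $h^*=h\sh$, so equality holds
throughout. Thus $h=|h|$. Since $\gamma$ is strictly decreasing, also
$|h|=h^*$ \cite[Theorem 3.4]{LL}. Hence $g=c\,\tau_\zeta g\sh$. The same
argument applies to $f$, and the lemma follows.

\bigskip\noindent
{\bf Proof of Theorem 1.2.}
By the bounds on $a$ and $b$, the spaces normed by $\|x^af\|_p$ and
$\|x^bg\|_{q'}$ embed continuously in $L^1+L^2$. Let $C$ be the best constant
for radial functions; we may assume it is finite. Since $p,q'\le2$, inequality
(\ref{Sr}) and Lemma 2.1(c) give
\begin{equation}\label{chain}
\int|\ip{S_rf}g|\,d\nu\le\int\ip{S_rf\sh}{g\sh}\,d\nu
\le C\|x^af\sh\|_p\|x^bg\sh\|_{q'}\le C\|x^af\|_p\|x^bg\|_{q'} .
\end{equation}
For bounded $g$ with compact support we have
$\ip{T_mf}g=\int\ip{S_rf}g\,d\nu$. So (i) follows by duality. By dominated
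convergence and Lemma 2.1(a), the identity extends to all $g$ with
$\|x^bg\|_{q'}<\infty$.

For (ii) let $f$ be extremal, and choose $g\ne0$ with
$\ip{T_mf}g=C\|x^af\|_p\|x^bg\|_{q'}$. Then equality holds throughout
(\ref{chain}), and
$$\re\ip{S_rf}g=\ip{S_rf\sh}{g\sh}$$
for $\nu$-almost every $r$. By continuity this holds on the support of $\nu$,
and in particular at $r=0$. At least one of $p,q'$ is less than two, so by
Lemma 2.1(c) we have $f\sh=f^*$ or $g\sh=g^*$. Lemma 3.1, with $f$ and $g$
interchanged if necessary, gives $f=c\,\tau_\zeta f\sh$ and
$g=c\,\tau_\zeta g\sh$.

Moving a ball off center strictly increases the integral of a positive power of
$|z|$ over it. So if $a+b>0$, equality in the last step of (\ref{chain}) forces
$\zeta=0$. This proves the theorem.

\section{Extension to magnetic ground states}

{\bf Proof of Theorem 1.4.}
Put $p=q'$, $\kappa=(2n+d)(1/2-1/q)$ and ${\cal K}=({\cal H}+\mu)^{-\sigma}$.
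Write $f_y=f(\cdot,y)$ and let $h_t$ be the heat kernel of $\R^d$. (For $d=0$
the variables $y,y'$ are to be omitted.) Then
\begin{equation}\label{K}
\ip{{\cal K}f}f=\frac1{\Gamma(\sigma)}\int_0^\infty t^{\sigma-1}e^{-\mu t}
\iint h_t(y-y')\,\ip{e^{-tL}f_y}{f_{y'}}\,dy\,dy'\,dt .
\end{equation}
The modulus of the kernel of $e^{-t{\cal H}}$ is the Euclidean convolution
kernel
$$(4\pi\sinh t)^{-n}e^{-|z|^2(\coth t)/4}\,h_t(y).$$
Its norm in $L^{q/2}$ is $O(t^{-\kappa})$ for $t\le1$ and $O(e^{-nt})$ for
$t\ge1$. As $\sigma>\kappa$ and $\mu>-n$, Young's inequality shows that
(\ref{K}) converges absolutely for $f\in L^p$ and defines a bounded form there.

Consequently ${\cal T}=({\cal H}+\mu)^{-\sigma/2}$ is bounded from $L^2$ to
$L^q$. Its norm is $1/S$, where $S$ is the infimum in the theorem, and
$\ip{{\cal K}f}f=\|{\cal T}^*f\|_2^2\le S^{-2}\|f\|_p^2$.

Let $u$ be a minimizer with $\|u\|_q=1$ and put $f=|u|^{q-2}u$. Then
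$\|f\|_p=1$ and
$$1=\ip uf=\ip{({\cal H}+\mu)^{\sigma/2}u}{{\cal T}^*f}
\le S\,\|{\cal T}^*f\|_2\le1 .$$
Hence $f$ maximizes $\ip{{\cal K}f}f$ on the unit ball of $L^p$, and
$u=S^2{\cal K}f$.

Define $\tilde f(\cdot,y)=(f_y)\sh$. This function is jointly measurable, since
the concave majorant can be computed from rational points and slopes. By
Lemma 2.1(c) we have $\|\tilde f\|_p\le1$. By (\ref{Sr}) and (\ref{K}) we have
$\ip{{\cal K}\tilde f}{\tilde f}\ge\ip{{\cal K}f}f$. Both inequalities must
therefore be equalities.

The first equality gives $(f_y)\sh=(f_y)^*$ for almost every $y$. The second
gives, for almost every $(y,y')$,
$$\re\ip{S_rf_y}{f_{y'}}=\ip{S_r(f_y)\sh}{(f_{y'})\sh}$$
for almost every $r$, and hence for $r=0$. Choose $y$ such that $f_y\ne0$,
$(f_y)\sh=(f_y)^*$, and the identity at $r=0$ holds for almost every $y'$.
Lemma 3.1 provides $c$ and $\zeta$, independent of $y'$, such that
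$f_{y'}=c\,\tau_\zeta(f_{y'})\sh$ for almost every $y'$. Thus
$$u=c\,\tau_\zeta v,\qquad v=\tilde f^{\,p-1}=S^2{\cal K}\tilde f .$$
The first formula for $v$ shows that it is radial and nonincreasing in $z$. The
second shows that it is positive.

It remains to treat the variable $y$. On functions radial in $z$ the operator
$e^{-tL}$ in (\ref{K}) has a positive kernel. Rearranging $\tilde f$ in $y$
preserves its $L^p$ norm and its radial symmetry in $z$. By Riesz's inequality
for $h_t$ it does not decrease (\ref{K}). So equality holds in Riesz's
inequality for almost every pair $\tilde f(z,\cdot)$, $\tilde f(z',\cdot)$.
Since $h_t$ is strictly symmetric decreasing, Lieb's strict rearrangement
inequality \cite[Theorem 3.9]{LL} shows that the two functions of such a pair
are symmetric nonincreasing about a common point. By Fubini's theorem one point
$y_0$ serves for almost all $z$. This completes the proof.

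\bigskip\noindent
Two cases are not covered by our method. The assumption $p\le2\le q$ enters
through Lemma 2.1(c), and we do not know whether Theorem 1.2 holds for
$p<q<2$. Nor do we treat the symmetry of ground states for those constant fields
in four or more dimensions whose nonzero components in normal form have
different strengths.

\end{document}
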